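\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\PB}{\textsc{PowerBasis}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Bern}{Bern}

\title{Maximum Coverage in Doubly Logarithmic Adaptive Rounds}
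\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximizing a monotone submodular function of $n$ elements under a cardinality constraint takes $\Omega(\log n/\log\log n)$ rounds of polynomially many value queries for any constant approximation, and $n^{\Omega(1)}$ rounds for the greedy ratio $1-1/e$. We show that the central special case, maximum coverage, needs exponentially fewer rounds. Our main contribution is a deterministic polynomial-time algorithm that exactly reconstructs any weighted coverage function on $m$ points in $\log_2\log_2 m+O(1)$ rounds. For coverage and facility location instances of polynomial size, this gives the ratio $1-1/e$ in $O(\log\log n)$ rounds, for every cardinality bound. We also prove a nearly matching lower bound: any constant approximation with polynomially many queries requires $\Omega(\log\log n/\log\log\log n)$ rounds, even for unweighted instances with $m\le n$. Together the two results determine the trade-off between rounds and queries: for every fixed $r$, the query complexity of a constant approximation in $r$ rounds is $n^{(\log n)^{1/r+o(1)}}$. For reconstruction, we show that $\Theta(\log\log n)$ rounds is tight.
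\end{abstract}

\section{Introduction}
In submodular maximization under a cardinality constraint (SMCC), we have a value oracle for a non-negative, monotone, submodular function $f$ on a ground set $\cN$ of $n$ elements. We seek a set of at most $k$ elements with the largest value. The standard example is \emph{maximum coverage}: each element covers some of $m$ weighted points, and $f(S)$ is the total weight covered by $S$. Many applications of SMCC have this form with $m=\poly(n)$. They include facility location, exemplar-based clustering, and influence maximization~\cite{KKT} over a fixed collection of sampled cascades.

\paragraph{The Greedy Algorithm.}
Repeatedly adding an element of largest marginal gain gives a $(1-1/e)$-approximation~\cite{NWF}. Improving this ratio is NP-hard already for maximum coverage~\cite{Feige}. For sequential polynomial-time algorithms, coverage is therefore as hard as the general problem.

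\paragraph{The Adaptive Complexity Model.}
The $k$ greedy steps must consult the oracle one after another. Balkanski and Singer~\cite{BS} proposed to measure such dependence by \emph{adaptivity}. An algorithm submits its queries in rounds, and each round may depend only on the answers to earlier rounds. The aim is to use few rounds and polynomially many queries.

\paragraph{The State-of-the-Art Adaptive Algorithms.}
For fixed $\eps>0$, several randomized algorithms achieve $1-1/e-\eps$ in $O(\log n)$ rounds~\cite{BRS19,EN,CQ,FMZ,CDK}. Cervenjak, Gan and Wirth~\cite{CGW} obtain this ratio in $O(\eps^{-2}\log(pk/\eps))$ rounds for $p$-superseparable functions. This class contains the coverage functions in which every point is covered by at most $p$ elements. Their bound is sublogarithmic when $pk=n^{o(1)}$.

\paragraph{Known Lower Bounds.}
For general SMCC, a constant approximation needs $\Omega(\log n/\log\log n)$ rounds~\cite{BS}, and the ratio $1-1/e$ needs $n^{\Omega(1)}$ rounds~\cite{LLV}. Neither result applies to coverage functions. For polynomial-size coverage functions, Balkanski, Rubinstein and Singer~\cite{BRS17} rule out a constant approximation from non-adaptive samples. We know of no earlier lower bound for coverage against two rounds.

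\paragraph{Our Research Question.}
Cervenjak et al.~\cite{CGW} point out that the worst-case functions are unlike those met in practice, and ask for an interesting class of instances with adaptivity $o(\log n)$. We take up their question for the class that accounts for the standard applications, with no restriction on $p$ or $k$.
\begin{center}
\emph{What is the adaptive complexity of maximum coverage?}
\end{center}
For instances of polynomial size, we show that the answer is $\log\log n$, up to a factor of $O(\log\log\log n)$.

\subsection{Our Contributions}
\paragraph{Parallel Algorithm for Maximum Coverage.}
Our algorithm \PB{} recovers all the points of a coverage function, with their weights, from $\poly(n,m)$ queries in $\log_2\log_2 m+O(1)$ rounds (Theorem~\ref{thm:alg}). It is deterministic and runs in polynomial time. Any optimization algorithm can then be run without further queries. We thus obtain the ratio $1-1/e$, with no loss of $\eps$, in a number of rounds that depends on neither $n$ nor $k$. The result extends to facility location, to proportional approval voting, and to other constraints (Corollary~\ref{cor:apps}).

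If every point is covered by at most $p\ge2$ elements, the algorithm also stops within $\lceil\log_2p\rceil$ rounds. It need not know $m$ or $p$. Table~\ref{tab:alg} compares it with earlier algorithms.

\begin{table}[ht]
\caption{Adaptivity with polynomially many queries. The two earlier coverage algorithms reconstruct $f$, after which greedy can be run.}
\label{tab:alg}
\begin{center}\small
\begin{tabular}{|l||l|c|c|}
\hline
\textbf{Result} & \textbf{Functions} & \textbf{Approx.} & \textbf{Adaptivity}\\
\hline\hline
Chen et al.~\cite{CDK} & general & $1-1/e-\eps$ & $O(\eps^{-2}\log(n/\eps))$\\
Cervenjak et al.~\cite{CGW} & $p$-superseparable & $1-1/e-\eps$ & $O(\eps^{-2}\log(pk/\eps))$\\
Chakrabarty, Huang~\cite{CH} & coverage & $1-1/e$ & $O(n)$\\
Erginbas et al.~\cite{EKPR} & coverage & $1-1/e$ & $O(p^2\log n)$\\
Theorem~\ref{thm:alg} & coverage & $1-1/e$ & $O(\min\{\log\log m,\log p\})$\\
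\hline
Balkanski, Singer~\cite{BS} & general & constant & $\Omega(\log n/\log\log n)$\\
Li et al.~\cite{LLV} & general & $1-1/e$ & $n^{\Omega(1)}$\\
Theorem~\ref{thm:lb} & coverage, $m\le n$ & constant & $\Omega(\log\log n/\log\log\log n)$\\
\hline
\end{tabular}
\end{center}
\end{table}

\paragraph{Lower Bound for Maximum Coverage.}
A randomized algorithm with polynomially many queries needs $(1-o(1))\log\log n/\log\log\log n$ rounds for any constant approximation (Theorem~\ref{thm:lb} and Corollary~\ref{cor:lb}). This holds for unweighted instances with at most $n$ points, for queries of any size, and with unlimited computation. For a fixed number $r$ of rounds, our bounds show that
\[
n^{\Omega((\log n/\log\log n)^{1/r})}\ \text{queries are necessary and}\ \ n^{O((\log n)^{1/r})}\ \text{are sufficient.}
\]

\paragraph{Simple Lower Bound for Reconstruction.}
Reconstructing a weighted coverage function with $m\le n$ from polynomially many queries takes $\Omega(\log\log n)$ rounds (Theorem~\ref{thm:rec}). For this task, \PB{} is optimal up to a constant factor.

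\subsection{Our Techniques}
The usual parallel algorithms repeatedly discard elements of small marginal gain. Ours works in the space of real functions on the unknown points. A value query reveals the inner product of two monomials in this space. However many monomials of degree at most $d$ there are, some $m+1$ of them span the rest. The pairwise products of these span all monomials of degree at most $2d$. One round of queries gives the Gram matrix of the products, from which we select a new basis. So each round doubles the degree, and degree $\log_2(m+1)$ already spans every function on the points.

The lower bound reverses this process. We maintain a random instance whose values on sets of size at most $d$ are known in advance. To make it hard for one more round, we scatter copies of its elements in a much larger ground set and add a random mask. On each part of the new instance, a first-round query either covers everything or touches at most $d$ old elements. In both cases it reveals nothing about the old instance.

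The main difficulty is to repeat this step, since small queries can now locate the copies. We cancel their signal by adding points of very small total weight. This is possible because each copy covers only a small fraction of what its original covers. The proof uses hypercontractivity and duality.

\subsection{Paper Structure}
Section~\ref{sec:related} discusses further related work, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} presents the algorithm. Sections~\ref{sec:lb} and~\ref{sec:rec} prove the lower bounds for maximization and reconstruction. Section~\ref{sec:conc} states what remains open.

\subsection{Additional Related Work}\label{sec:related}
\paragraph{Reconstruction from Queries and Moments.}
Chakrabarty and Huang~\cite{CH} reconstruct coverage functions with $O(nm)$ queries. Erginbas et al.~\cite{EKPR} learn sparse polynomials of degree $p$ on $\{0,1\}^n$, with coefficients of either sign, in $O(p^2\log n)$ rounds. Both use far fewer queries than we do.

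Recovering a finitely supported measure from moment matrices and multiplication operators is classical. It underlies the Buchberger--M\"oller algorithm~\cite{MB}, flat extension theorems~\cite{CF,LM}, and multivariate Prony methods~\cite{Sauer}. Our stopping test and our use of multiplication operators come from this line of work. The step that saves rounds is to multiply a pruned basis by itself, much as repeated squaring speeds up the computation of Krylov spaces.

\paragraph{Lower Bound Constructions.}
Three ingredients of Section~\ref{sec:lb} appear in the non-adaptive bound of~\cite{BRS17}: functions that agree on small sets, masks against large queries, and limited independence to keep the instance small. Our construction makes these ingredients recursive. The duality between low-degree polynomials and distributions with equal marginals is standard; see~\cite{BIVW}.

\paragraph{Other Classes and Models.}
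Kupfer et al.~\cite{KQBS} show that gross substitutes functions need nearly logarithmic adaptivity when only feasible sets may be queried. Filmus, Schwartz and Smal~\cite{FSS} separate the approximation ratios of coverage and general submodular functions for $k=n/2$. Assadi and Khanna~\cite{AK} study rounds of communication for maximum coverage when the sets are distributed among machines, which is a different model from ours.

\section{Preliminaries}\label{sec:prelim}
Logarithms have base $2$ unless indicated, and $[T]=\{1,\dots,T\}$. An \emph{$r$-round algorithm} makes at most $r$ rounds of queries and then returns its output. The oracle returns exact values. We identify sets with their indicator vectors, and $\one$ is the all-ones vector. Polynomials in indicator variables are multilinear.

\subsection{Coverage Functions}
We identify a point with the set $U$ of elements that cover it. A \emph{measure} on $2^X$ gives a weight $\mu(U)\ge0$ to each $U\subseteq X$. Its \emph{atoms} are the sets of positive weight, and its \emph{mass} is the total weight. We write $\mu[P]=\sum_U\mu(U)P(U)$.

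\begin{definition}[Coverage function]
The coverage function of $\mu$ is
\[
f_\mu(S)=\mu\{U:U\cap S\ne\varnothing\}.
\]
Its \emph{points} are the non-empty atoms, and its \emph{frequency} is the largest size of a point. We put $\OPT_k(\mu)=\max_{|S|\le k}f_\mu(S)$. An \emph{unweighted} instance is a multiset of points of weight one, and its points are counted with multiplicity.
\end{definition}

\begin{definition}[$d$-equivalence]
Measures $\mu,\mu'$ on $2^X$ are \emph{$d$-equivalent} if $\mu\{U\supseteq A\}=\mu'\{U\supseteq A\}$ for all $A$ with $0\le|A|\le d$.
\end{definition}

Equivalently, $\mu[P]=\mu'[P]$ for every polynomial $P$ of degree at most $d$, that is, the marginals on any $d$ elements agree. Such measures have equal mass, and $f_\mu(S)=f_{\mu'}(S)$ for $|S|\le d$. If $d,|X|\ge2$, the definition involves at most $|X|^d$ sets $A$. By Carath\'eodory's theorem for cones, every measure is then $d$-equivalent to one with at most $|X|^d$ atoms.

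For $u\in[0,1]^X$, let $\Bern(u)$ be the product distribution with marginals $u$. Note that $\Bern(u)[P]=P(u)$.

\subsection{An Overview of Reconstruction by Refinement}
The algorithm of~\cite{CH} groups the points according to which of the first $i$ elements cover them. It uses queries to split each group by element $i+1$, and discards the empty groups. There are never more than $m$ groups, but each of the $n$ stages depends on the previous one. Our algorithm ends with the same refinement, after learning enough to carry it out without the oracle.

\section{Parallel Algorithm for Maximum Coverage}\label{sec:alg}
\subsection{\PB{}}
Algorithm~\ref{alg:pb} has a parameter $h$ that trades queries for rounds. The choice $h=2$ gives a polynomial-time algorithm.

\begin{theorem}\label{thm:alg}
Let $f$ be a coverage function with $n$ elements, $m\ge1$ points and frequency $p$, and put $D=\min\{p,\log(m+1)\}$. Given only $\cN$, an integer $h\ge2$ and the oracle, \PB{} deterministically returns all points of $f$ and their weights. It uses
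\begin{itemize}
\item at most $\max\{1,\lceil\log_hD\rceil\}$ rounds,
\item at most $(n+1)(n+m)^{2h}$ queries per round, and
\item for rational weights, time $(n+m)^{O(h)}$ times a polynomial in their bit length.
\end{itemize}
For $h=2$, every queried set has size at most $4D+1$.
\end{theorem}

\paragraph{Description of \PB{}.}
The number $W=1+\sum_{e\in\cN}f(\{e\})$ exceeds the total weight of the points. Give the excess to the atom $\varnothing$, which does not affect $f$. Let $\mu$ be the resulting measure and $\cU$ its set of $m+1$ atoms. On $\R^{\cU}$ we use the inner product $\langle g,g'\rangle=\sum_{U\in\cU}\mu(U)g(U)g'(U)$, which is positive definite.

For $A\subseteq\cN$, let $\chi_A\in\R^{\cU}$ be the indicator of the atoms disjoint from $A$, and abbreviate $\chi_{\{e\}}$ to $\chi_e$. Then
\begin{equation}\label{eq:gram}
\chi_\varnothing=1,\qquad \chi_A\chi_{A'}=\chi_{A\cup A'},\qquad
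\langle\chi_A,\chi_{A'}\rangle=W-f(A\cup A').
\end{equation}
Put $V_d=\operatorname{span}\{\chi_A:|A|\le d\}$. Round $t$ finds a basis of $V_{h^t}$ and tests whether this space is closed under multiplication by every $\chi_e$. The first round includes all singleton queries, so $W$ is known when it is first needed.

\begin{algorithm}[ht]
\caption{}\label{alg:pb}
\begin{algorithmic}[1]
\Procedure{PowerBasis}{$f,\cN,h$}
\State $\cB_0\gets\{\varnothing\}\cup\{\{e\}:e\in\cN\}$
\For{$t=1,2,\dots$}
\State $\cC_t\gets\{A_1\cup\dots\cup A_h:A_1,\dots,A_h\in\cB_{t-1}\}$
\State in one round, query $f(A\cup A')$ and $f(A\cup A'\cup\{e\})$ for all $A,A'\in\cC_t$, $e\in\cN$
\State choose a maximal $\cB_t\subseteq\cC_t$ with $G=(W-f(A\cup A'))_{A,A'\in\cB_t}$ non-singular
\State $M_e\gets G^{-1}G_e$ for each $e$, where $G_e=(W-f(A\cup A'\cup\{e\}))_{A,A'\in\cB_t}$
\If{$M_e^2=M_e$ for all $e\in\cN$}\label{line:test}
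\State \Return the points and weights computed in Lemma~\ref{lem:decode}
\EndIf
\EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{corollary}\label{cor:apps}
Each of the following functions can be reconstructed, and hence maximized within $1-1/e$ under a cardinality constraint, in deterministic polynomial time:
\begin{enumerate}
\item a coverage function on $m$ points, in $O(\log\log m)$ rounds;
\item a facility location function $\sum_{i=1}^m\max_{e\in S}s_{ie}$ with unknown $s_{ie}\ge0$, in $O(\log\log(nm))$ rounds;
\item a function $F(S)=\sum_{i=1}^mw_i\varphi(|S\cap U_i|)$ with unknown $w_i>0$ and $U_i$, in $O(\log\log m)$ rounds. Here $\varphi$ is known, non-decreasing and concave, $\varphi(0)=0$, and the differences $\delta_j=\sum_{l=0}^j(-1)^{j-l}\binom jl\varphi(l)$ are non-zero for $j\ge1$.
\end{enumerate}
\end{corollary}

The third item includes proportional approval voting, where $\varphi(l)=1+\frac12+\dots+\frac1l$ and $\delta_j=(-1)^{j-1}/j$. Reconstruction does not depend on the constraint. The same numbers of rounds of value queries therefore give the ratio $1-1/e$ under a knapsack constraint~\cite{Svi} and, in expectation, under a matroid constraint~\cite{CCPV}.

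\paragraph{Deriving Corollary~\ref{cor:apps}.}
The first item is Theorem~\ref{thm:alg} with $h=2$, followed by greedy. For the second, let $0=t_0<t_1<\dots<t_l$ list zero and the distinct positive values $s_{ie}$ of client $i$. The term of this client is the coverage function with points $\{e:s_{ie}\ge t_j\}$ of weight $t_j-t_{j-1}$. There are at most $nm$ points in total.

For the third, let $\mu$ give weight $w_i$ to $U_i$. For $A\ne\varnothing$,
\[
\sum_{S\subseteq A}(-1)^{|A\setminus S|}F(S)=\delta_{|A|}\,\mu\{U\supseteq A\}.
\]
By inclusion--exclusion, $f_\mu(S)$ is thus determined by the values of $F$ on the subsets of $S$. Each query of \PB{} can be replaced by at most $2^{4D+1}\le2(m+1)^4$ simultaneous queries to $F$.

\subsection{Analysis of \PB{}}
\paragraph{The Degree Needed.}
The first lemma is a standard interpolation bound.

\begin{lemma}\label{lem:degree}
$V_{\lfloor D\rfloor}=\R^{\cU}$.
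\end{lemma}
\begin{proof}
The space $V_d$ consists of the restrictions to $\cU$ of the polynomials of degree at most $d$, since $\chi_A$ is the restriction of $\prod_{e\in A}(1-x_e)$.

The monomials $\prod_{e\in U}x_e$, for $U\in\cU$, have degree at most $p$. If $\cU$ is ordered by size, their evaluation matrix on $\cU$ is triangular with unit diagonal. Hence $V_p=\R^{\cU}$.

Next we show by induction on $s$ that every function on $s$ distinct Boolean vectors agrees with a polynomial of degree at most $\log s$. This is clear for $s=1$. For $s>1$, split the vectors by a non-constant coordinate $e$. Let $\ell\in\{x_e,1-x_e\}$ be the indicator of a side with at most $s/2$ vectors. Interpolate the function on the side $\ell=0$ by $P_0$, of degree at most $\log s$. Interpolate the remaining error on the side $\ell=1$ by $P_1$, of degree at most $\log s-1$. Then $P_0+\ell P_1$ is as required.
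\end{proof}

\paragraph{Progress in Each Round.}
\begin{lemma}\label{lem:basis}
For $t\ge1$, the sets in $\cC_t$ have size at most $h^t$, and $\{\chi_A:A\in\cB_t\}$ is a basis of $V_{h^t}$. In particular, $|\cB_t|\le m+1$.
\end{lemma}
\begin{proof}
By induction, or by definition when $t=1$, the sets in $\cB_{t-1}$ have size at most $h^{t-1}$ and their functions span $V_{h^{t-1}}$. This gives the size bound.

If $|A|\le h^t$, then $\chi_A$ is a product of $h$ functions in $V_{h^{t-1}}$. Expanding each factor over $\cB_{t-1}$ and using \eqref{eq:gram} writes $\chi_A$ as a linear combination of the functions indexed by $\cC_t$. These functions therefore span $V_{h^t}$. The matrix $G$ is a Gram matrix for a positive definite inner product, so it is non-singular exactly when the chosen functions are linearly independent.
\end{proof}

\begin{lemma}\label{lem:test}
The test in Line~\ref{line:test} succeeds if and only if $V_{h^t}=\R^{\cU}$. In that case $M_e$ is the matrix of multiplication by $\chi_e$ in the basis indexed by $\cB_t$.
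\end{lemma}
\begin{proof}
By \eqref{eq:gram}, column $A$ of $M_e$ holds the coordinates of the orthogonal projection of $\chi_e\chi_A$ onto $V_{h^t}$. If $V_{h^t}=\R^{\cU}$, then $M_e$ represents multiplication by $\chi_e$, and $M_e^2=M_e$ because $\chi_e^2=\chi_e$.

Conversely, $M_e^2=M_e$ implies $G_eG^{-1}G_e=G_e$. The $(A,A)$ entry on the left is the squared norm of the projection of $\chi_e\chi_A$. The same entry on the right is the squared norm of $\chi_e\chi_A$. Hence $\chi_e\chi_A\in V_{h^t}$. So $V_{h^t}$ contains $1$ and is closed under multiplication by every $\chi_e$. It therefore contains every $\chi_A$, and it equals $\R^{\cU}$ by Lemma~\ref{lem:degree}.
\end{proof}

\paragraph{Recovering the Points.}
\begin{lemma}\label{lem:decode}
Once the test succeeds, the points and weights can be computed in polynomial time without further queries.
\end{lemma}
\begin{proof}
Represent functions by their coordinates in the final basis, and let $b=(W-f(A))_{A\in\cB_t}$. The constant function $1$ has coordinates $G^{-1}b$. Start with a list containing this vector. For each $e\in\cN$ in turn, replace every vector $y$ on the list by $M_ey$ and $(I-M_e)y$, and delete the zero vectors.

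By Lemma~\ref{lem:test}, the list always consists of the indicators of the classes of atoms that agree on the elements processed so far. It has at most $m+1$ entries, and it ends with one indicator $y_U$ for each $U\in\cU$. We have $e\in U$ exactly when $M_ey_U=0$, and $\mu(U)=b^{\mathsf T}y_U$. Finally, discard $U=\varnothing$. Each vector on the list expresses a $0/1$ function in a basis of $0/1$ functions, so it has polynomial bit length by Cramer's rule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By Lemmas~\ref{lem:degree}--\ref{lem:decode}, the algorithm returns the correct answer no later than the first round $t\ge1$ with $h^t\ge D$. Since $|\cB_{t-1}|\le\max\{n,m\}+1\le n+m$, we have $|\cC_t|\le(n+m)^h$. This gives the query bound. All computation is linear algebra on matrices of at most this dimension. For $h=2$, the queried sets have size at most $2\cdot2^t+1\le4D+1$.
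\end{proof}

\section{Lower Bound for Maximum Coverage}\label{sec:lb}
\begin{theorem}\label{thm:lb}
Let $c,r\ge1$ be integers, let $\Gamma=(2^{18}cr)^r$, and let $n\ge\Gamma^\Gamma$. There is a $k$ with the following property. For every randomized $r$-round algorithm that makes at most $n^c$ queries and returns a set $S$ with $|S|\le k$, some unweighted coverage function $f$ with $n$ elements and at most $n$ points satisfies
\[
\E[f(S)]<n^{-1/\Gamma}\max_{|O|\le k}f(O).
\]
\end{theorem}

\begin{corollary}\label{cor:lb}
For coverage functions with $n$ elements and at most $n$ points, weighted or unweighted, the following hold for large $n$.
\begin{enumerate}
\item Fix $c$ and $0<\delta<1$. With $n^c$ queries and $(1-\delta)\log\log n/\log\log\log n$ rounds, no algorithm achieves the ratio $2^{-(\log n)^\delta}$.
\item Fix $r$. In $r$ rounds, the ratio $1/\log n$ requires $n^{\Omega((\log n/\log\log n)^{1/r})}$ queries, while $n^{O((\log n)^{1/r})}$ queries suffice for the ratio $1-1/e$.
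\end{enumerate}
\end{corollary}

\paragraph{Deriving Corollary~\ref{cor:lb}.}
In the first item, $2^{18}cr\le\log\log n$ for large $n$, so $\Gamma\le(\log n)^{1-\delta}$. In the second, choose $c=\lfloor(\log n/\log\log n)^{1/r}/(2^{18}r)\rfloor$, so that $\Gamma\le\log n/\log\log n$. In both cases $\Gamma^\Gamma\le n$ and Theorem~\ref{thm:lb} applies. The upper bound is Theorem~\ref{thm:alg} with $h=\lceil(\log(n+1))^{1/r}\rceil$.

\paragraph{Description of the Hard Instances.}
Our induction charges a price per selected element in place of the cardinality constraint. This allows us to pass to solutions whose size is controlled only in expectation.

\begin{definition}[Hard family]
An \emph{$(N,d,L)$-family} is a finitely supported distribution over measures on $2^X$, where $|X|=N$, such that all weights are multiples of $1/L$ and all members are $d$-equivalent. Their common mass is the mass of the family. The family is \emph{$(j,Q,a,\alpha)$-hard} if every randomized $j$-round algorithm that makes at most $Q$ queries to $f_\mu$ and returns a set $S\subseteq X$ of any size satisfies
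\[
\E\bigl[f_\mu(S)-|S|/a\bigr]\le\alpha.
\]
The expectation is over the algorithm and a random member $\mu$.
\end{definition}

Section~\ref{sec:hide} shows how to make certain measures $d$-equivalent by adding little mass. Section~\ref{sec:lift} uses this to lift a hard family to one that is hard for an extra round. Section~\ref{sec:params} iterates the lift.

\subsection{Hiding Low-Order Marginals}\label{sec:hide}
\paragraph{Two Classical Inequalities.}
Markov's polynomial inequality~\cite{BE} states that a univariate polynomial $H$ of degree at most $d$ has $\max_{[0,1]}|H'|\le2d^2\max_{[0,1]}|H|$.

We also use hypercontractivity. If the variables $\eta_y$ are independent, with mean zero and $|\eta_y|\le s_y$, then for every $t\ge2$ and all real coefficients $c_A$,
\begin{equation}\label{eq:bonami}
\Bigl\|\sum_Ac_A\prod_{y\in A}\eta_y\Bigr\|_t^2\le\sum_Ac_A^2\prod_{y\in A}(t-1)s_y^2 .
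\end{equation}
When each $\eta_y$ is uniform on $\{\pm s_y\}$, this is Bonami's inequality~\cite[Chapter~9]{OD}. The general case follows by Jensen's inequality, after rounding each $\eta_y$ independently to $\pm s_y$ with conditional mean $\eta_y$.

\paragraph{Perturbed Product Distributions.}
Fix a finite set $Y$ and an integer $d\ge2$, and put $\kappa=1/(16d^2)$. Let $\nu$ be the distribution on $2^Y$ obtained by choosing $\theta$ uniformly from $[\kappa,1-\kappa]$ and then sampling from $\Bern(\theta\one)$.

\begin{lemma}\label{lem:perturb}
Let $0<\zeta\le1$, and let $b\in\R^Y$ satisfy $\|b\|_2\le2^{-20}d^{-9}\zeta$. For every $\theta_0\in[0,1]$ and every polynomial $P$ of degree at most $d$,
\[
|P(\theta_0\one+b)-P(\theta_0\one)|\le\zeta\,\E_\nu|P| .
\]
\end{lemma}
\begin{proof}
Put $\beta=\|b\|_2$ and $H(\theta)=P(\theta\one+b)-P(\theta\one)$. We first bound $H$ on $[\kappa,1-\kappa]$ and then extrapolate.

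Fix $\theta\in[\kappa,1-\kappa]$, and take expectations and norms over $x\sim\Bern(\theta\one)$. Define
\[
\eta_y=\frac{b_y(x_y-\theta)}{\theta(1-\theta)},\qquad \Lambda=\prod_{y\in Y}(1+\eta_y).
\]
We have $\E[1+\eta_y]=1$ and $\E[x_y(1+\eta_y)]=\theta+b_y$. By multilinearity, $H(\theta)=\E[P\cdot(\Lambda-1)]$. Since $|\eta_y|\le|b_y|/\kappa$ and $d\beta^2/\kappa^2\le1$, inequality \eqref{eq:bonami} gives
\[
\|\Lambda-1\|_d^2\le\prod_y\bigl(1+db_y^2/\kappa^2\bigr)-1\le2d\beta^2/\kappa^2 .
\]

Now expand $P$ in the products of the variables $(x_y-\theta)/\sqrt{\theta(1-\theta)}$. These products are orthonormal, and each variable is bounded by $\kappa^{-1/2}$. So \eqref{eq:bonami} gives $\|P\|_4^2\le(3/\kappa)^d\|P\|_2^2$. H\"older's inequality gives $\|P\|_2^3\le\|P\|_1\|P\|_4^2$, and hence $\|P\|_2\le(3/\kappa)^d\|P\|_1$. Applying it twice more,
\[
\|P\|_{d/(d-1)}\le\|P\|_1^{1-2/d}\|P\|_2^{2/d}\le9\kappa^{-2}\|P\|_1
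\]
and
\begin{equation}\label{eq:inner}
|H(\theta)|\le\|P\|_{d/(d-1)}\|\Lambda-1\|_d\le9\sqrt{2d}\,\kappa^{-3}\beta\;\E_{\Bern(\theta\one)}|P| .
\end{equation}

Let $H^*=\max_{[0,1]}|H|$. The polynomial $H$ has degree at most $d$. By Markov's inequality, $|H|\ge H^*/2$ on a subinterval of $[0,1]$ of length $1/(4d^2)=4\kappa$. A part of length at least $2\kappa$ lies in $[\kappa,1-\kappa]$. The average of $|H|$ over $[\kappa,1-\kappa]$ is therefore at least $\kappa H^*$. Averaging \eqref{eq:inner} yields
\[
H^*\le9\sqrt{2d}\,\kappa^{-4}\beta\,\E_\nu|P|\le2^{20}d^9\beta\,\E_\nu|P|\le\zeta\,\E_\nu|P|.\qedhere
\]
\end{proof}

\begin{lemma}[Hiding]\label{lem:hide}
Let $|Y|,d\ge2$, $0<\zeta\le1$ and $\theta_0\in[0,1]$, and let $L\ge2|Y|^{3d}/\zeta$ be an integer. Let $\sigma_1,\dots,\sigma_s$ be measures on $2^Y$ with a common mass $w\le2$ and with weights that are multiples of $1/L$. Suppose each $\sigma_i$ is $d$-equivalent to a non-negative combination of distributions $\Bern(\theta_0\one+b)$ with $\|b\|_2\le2^{-20}d^{-9}\zeta$.

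Then there are measures $\xi_1,\dots,\xi_s$, of mass at most $3\zeta$ and with weights that are multiples of $1/L$, such that all the $\sigma_i+\xi_i$ are $d$-equivalent.
\end{lemma}
\begin{proof}
We first allow real weights. Consider the linear functional $P\mapsto\sigma_i[P]-wP(\theta_0\one)$ on polynomials of degree at most $d$. By Lemma~\ref{lem:perturb}, its absolute value is at most $2\zeta\,\E_\nu|P|$. By the Hahn--Banach theorem, it equals $P\mapsto\E_\nu[\phi_iP]$ for some function $\phi_i$ with $|\phi_i|\le2\zeta$. Taking $P=1$ shows that $\E_\nu\phi_i=0$. So $\xi_i'=(2\zeta-\phi_i)\nu$ is a non-negative measure of mass $2\zeta$, and
\[
(\sigma_i+\xi'_i)[P]=wP(\theta_0\one)+2\zeta\,\E_\nu P
\]
does not depend on $i$.

It remains to round the weights. Put $K=|Y|^d$. Replace $\xi'_i$ by a $d$-equivalent measure with at most $K$ atoms, and round its weights down to multiples of $1/L$. Call the result $\xi''_i$. For $|A|\le d$, the error
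\[
\eps_i(A)=(\sigma_1+\xi_1'')\{U\supseteq A\}-(\sigma_i+\xi_i'')\{U\supseteq A\}
\]
is a multiple of $1/L$ of absolute value at most $K/L$. For $|U|\le d$, put
\[
\tau_i(U)=\sum_{A\supseteq U,\ |A|\le d}(-1)^{|A\setminus U|}\eps_i(A).
\]
Then $|\tau_i(U)|\le K^2/L$, and M\"obius inversion gives $\sum_{U\supseteq A,\,|U|\le d}\tau_i(U)=\eps_i(A)$.

Obtain $\xi_i$ from $\xi''_i$ by adding the non-negative weight $\tau_i(U)+K^2/L$ to every $U$ with $|U|\le d$. The terms $\tau_i$ cancel the errors, and the terms $K^2/L$ are the same for all $i$. The added mass is at most $2K^3/L\le\zeta$.
\end{proof}

\subsection{Adding One Round}\label{sec:lift}
\begin{lemma}[Lifting]\label{lem:lift}
Let $N,N',a,R,z$ be powers of two and $d,d'$ integers with
\[
z\ge2^{20},\qquad \max\{a,R,z\}\le N,\qquad N'\ge N^{54},\qquad 2\le d'\le\min\{d,z\}.
\]
Put $q=N^{25}$, $T=Rq/a$ and $M=(N')^{d'}$. Let $\cF$ be an $(N,d,L)$-family of mass $w\le2-3/z$. There is an $(N',d',LM^4)$-family $\cF'$, of mass at most $w+3/z$, with the following properties.
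\begin{enumerate}
\item If $\OPT_k\ge\omega$ for all members of $\cF$, then $\OPT_{kT}\ge(1-1/R)\omega$ for all members of $\cF'$.
\item If $w\le1$, then $\cF'$ is $(0,Q,q/4,3/z)$-hard for every $Q$.
\item If $j\ge1$, $\cF$ is $(j-1,QM,a,\alpha)$-hard, and $QMz\le(N')^{d/2}$, then $\cF'$ is $(j,Q,q/4,\alpha+5/z)$-hard.
\end{enumerate}
\end{lemma}

The rest of this subsection proves the lemma.

\paragraph{Description of the Lift.}
Let $X$ be the ground set of $\cF$, and let $Y$ be the field with $N'$ elements. Note that
\begin{equation}\label{eq:sparse}
NTa/N'=NRq/N'\le N^{27}/N'\le(N')^{-1/2}.
\end{equation}
Identify the set $[q]$ of \emph{colors} with $\mathbb F_2^{\log q}$, and fix a surjective $\mathbb F_2$-linear map $\pi$ from $Y$ to the colors. Independently draw
\begin{itemize}
\item a member $\mu$ of $\cF$,
\item a uniformly random injection $\iota:X\times[T]\to Y$, and
\item a uniformly random function $v:Y\to[q]$.
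\end{itemize}
We call the elements $\iota(e,1),\dots,\iota(e,T)$ the \emph{copies} of $e$.

Each of the $M$ univariate polynomials $g$ over $Y$ of degree less than $d'$ defines a coloring $y\mapsto v(y)+\pi(g(y))$. For fixed $v$ and uniform $g$, the colors are uniform and $d'$-wise independent. For fixed $g$ and uniform $v$, they are uniform and fully independent. An element of $Y$ is \emph{$g$-masking} if its color is $1$, and \emph{$g$-active} if its color lies in $[a]$. For $U\subseteq X$, let
\[
U^g=\{\text{$g$-masking elements}\}\cup\{\text{$g$-active copies of elements of }U\}.
\]
The measure $\sigma_{\mu,\iota,v}$ places weight $\mu(U)/M$ on $U^g$ for every pair $(U,g)$. It has mass $w$.

\begin{claim}\label{cl:correct}
There are measures $\xi_\iota$, depending only on $\iota$, such that all the measures $\sigma_{\mu,\iota,v}+\xi_\iota$ are $d'$-equivalent. Each $\xi_\iota$ has mass at most $3/z$ and weights that are multiples of $1/(LM^4)$.
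\end{claim}
\begin{proof}
Let $b_{\iota,U}\in\R^Y$ equal $(a-1)/q$ on the copies of elements of $U$, and $0$ elsewhere. By $d'$-wise independence, $\sigma_{\mu,\iota,v}$ is $d'$-equivalent to
\[
\sum_U\mu(U)\Bern(q^{-1}\one+b_{\iota,U}).
\]
A marginal of this mixture on $d'$ elements of $Y$ depends only on a marginal of $\mu$ on at most $d'\le d$ elements of $X$. So for fixed $\iota$, the $d'$-equivalence class of $\sigma_{\mu,\iota,v}$ depends on neither $\mu$ nor $v$. Moreover,
\[
\|b_{\iota,U}\|_2^2\le NT(a/q)^2=NRa/q\le N^{-22},
\]
so $\|b_{\iota,U}\|_2\le z^{-11}\le2^{-20}(d')^{-9}z^{-1}$. Apply Lemma~\ref{lem:hide} to one representative for each $\iota$, with degree $d'$, $\theta_0=1/q$, $\zeta=1/z$, and denominator $LM^4\ge2zM^3$.
\end{proof}

Let $\cF'$ be the distribution of $\mu'=\sigma_{\mu,\iota,v}+\xi_\iota$. By Claim~\ref{cl:correct}, it is an $(N',d',LM^4)$-family of mass at most $w+3/z\le2$.

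For $S\subseteq Y$, let $S_g$ be the set of $e\in X$ that have a $g$-active copy in $S$. Writing $\E_g$ for the average over $g$, we have
\begin{equation}\label{eq:value}
f_{\mu'}(S)=f_{\xi_\iota}(S)+\E_g
\begin{cases}
w&\text{if $S$ contains a $g$-masking element,}\\
f_\mu(S_g)&\text{otherwise.}
\end{cases}
\end{equation}
Each element is masking for a fraction $1/q$ of the polynomials and active for a fraction $a/q$. So for every $\mu,\iota,v$ and $S$,
\begin{equation}\label{eq:upper}
f_{\mu'}(S)\le\frac3z+\frac{2|S|}q+\E_gf_\mu(S_g),\qquad \E_g\frac{|S_g|}a\le\frac{|S|}q .
\end{equation}

\paragraph{Value of the Optimum.}
Let $O$ attain $\OPT_k(\mu)$, and let $O'$ be the set of at most $kT$ copies of its elements. Take an atom $U$ that meets $O$, and fix $e\in U\cap O$. For uniform $g$, the number of $g$-active copies of $e$ has mean $R$. Its variance is at most $R$, by pairwise independence. By Chebyshev's inequality, $O'$ meets $U^g$ for at least a fraction $1-1/R$ of the polynomials. Summing over $U$ proves the first property.

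\paragraph{Hardness for Zero Rounds.}
A set $S$ chosen without queries is independent of $\iota$ and $v$. Condition on $S$. If $w\le1$, then $f_\mu(S_g)\le|S_g|$. By \eqref{eq:sparse}, $\E|S_g|\le|S|(NT/N')(a/q)\le|S|/q$. So \eqref{eq:upper} gives $\E f_{\mu'}(S)\le3/z+3|S|/q$, which proves the second property.

\paragraph{Eliminating the First Round.}
Call $S\subseteq Y$ \emph{revealing} if, for some $g$, it contains no $g$-masking element and $|S_g|>d$.

\begin{claim}\label{cl:reveal}
A fixed set $S$ is revealing with probability at most $M(N')^{-d/2}$ over $\iota$ and $v$.
\end{claim}
\begin{proof}
Let $s=|S|$; we may assume $s>d$. Fix $g$. If $g$ witnesses that $S$ is revealing, then some $d+1$ elements of $S$ are $g$-active copies and none of the others is $g$-masking. Any given $d+1$ elements are all copies with probability at most $(NT/N')^{d+1}$. The colors are independent of each other and of $\iota$. The probability for this $g$ is therefore at most
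\[
\binom s{d+1}\Bigl(\frac{NT}{N'}\cdot\frac aq\Bigr)^{d+1}\Bigl(1-\frac1q\Bigr)^{s-d-1}
=\Bigl(\frac{NTa}{N'}\Bigr)^{d+1}\Pr\bigl[\mathrm{Bin}(s,1/q)=d+1\bigr].
\]
By \eqref{eq:sparse}, this is at most $(N')^{-d/2}$. Take a union bound over $g$.
\end{proof}

Let $\mathsf A'$ be a $j$-round algorithm for $\cF'$ with at most $Q$ queries. We construct an algorithm $\mathsf A$ for $\cF$. It draws $\iota$ and $v$ itself, so it knows $\xi_\iota$, and it simulates $\mathsf A'$ on $f_{\mu'}$ as follows.
\begin{enumerate}
\item If a first-round query of $\mathsf A'$ is revealing, $\mathsf A$ aborts and returns $\varnothing$.
\item Otherwise, $\mathsf A$ answers the first round by \eqref{eq:value} without using its oracle. Every value $f_\mu(S_g)$ that it needs has $|S_g|\le d$, and so is the same for all members of $\cF$.
\item It answers each later query by \eqref{eq:value}, using at most $M$ simultaneous queries to $f_\mu$.
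\item When $\mathsf A'$ returns $S$, it returns $S_g$ for a uniformly random $g$.
\end{enumerate}
Thus $\mathsf A$ uses $j-1$ rounds and at most $QM$ queries. The first-round queries of $\mathsf A'$ are independent of $\iota$ and $v$. By Claim~\ref{cl:reveal}, the probability of aborting is at most $QM(N')^{-d/2}\le1/z$.

Let $S$ be the output of $\mathsf A'$ on the true oracle $f_{\mu'}$, with the same random bits. If there is no abort, the simulation is exact, and \eqref{eq:upper} gives
\[
f_{\mu'}(S)-\frac{4|S|}q\le\frac3z+\E_g\Bigl[f_\mu(S_g)-\frac{|S_g|}a\Bigr].
\]
If there is an abort, the left side is at most $2$, while the output of $\mathsf A$ has value and size zero. Taking expectations and using the hardness of $\cF$, we get $\E[f_{\mu'}(S)-4|S|/q]\le\alpha+3/z+2/z$. This proves the third property and completes the proof of Lemma~\ref{lem:lift}.\qed

\subsection{Proof of Theorem~\ref{thm:lb}}\label{sec:params}
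\paragraph{Parameters.}
Put $\rho=54cr$, and let $R$ be the power of two with $2(r+1)\le R<4(r+1)$. Let $z$ be the largest power of two with $z^{972r\rho^r}\le n$, and put $\Delta=z^{108\rho^r}$. We have $\Gamma\ge4\cdot972\,r\rho^r$, because $(2^{18}/54)^r\ge3888r$. Since $n^{1/\Gamma}\ge\Gamma$, it follows that
\begin{equation}\label{eq:z}
z>\tfrac12n^{4/\Gamma}\ge\tfrac12\Gamma^3n^{1/\Gamma}\ge\Gamma^3,
\qquad \Delta^{9r}\le n\le\Delta^{18r}.
\end{equation}
Set $N_0=a_0=z$ and $d_0=2\rho^r$. For $1\le j\le r+1$, set
\[
N_j=z^{54\rho^{j-1}},\qquad d_j=2\rho^{r+1-j},\qquad a_j=N_{j-1}^{25}/4,\qquad Q_j=n^c\Delta^{r+1-j}.
\]
Then $N_j^{d_j}=\Delta$ for all $j\ge1$.

\paragraph{The Families.}
Let $\cF_0$ have a single member, which gives weight $1$ to one singleton in a ground set of size $N_0$. This is an $(N_0,d_0,1)$-family. For $j=1,\dots,r+1$, obtain $\cF_j$ from $\cF_{j-1}$ by Lemma~\ref{lem:lift}, with
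\[
(N,N',a,d,d')=(N_{j-1},N_j,a_{j-1},d_{j-1},d_j).
\]
The hypotheses hold. Indeed, $N_j\ge N_{j-1}^{54}$ and $a_{j-1}\le N_{j-1}$, and \eqref{eq:z} gives $z\ge\max\{2^{20},d_0,R,3(r+1)\}$. In particular, the mass bound $1+3j/z$ for $\cF_j$ never exceeds $2$. Every step has $M=\Delta$.

We claim that $\cF_j$ is $(j-1,Q_j,a_j,5j/z)$-hard for $j\ge1$. For $j=1$, this follows from the second property in Lemma~\ref{lem:lift}. For $j\ge2$, it follows by induction from the third, because $Q_j\Delta=Q_{j-1}$ and
\[
Q_j\Delta z\le\Delta^{18cr+r+1}\le\Delta^{\rho/2}=N_j^{d_{j-1}/2}.
\]

\paragraph{Approximation Factor.}
Put $k_0=1$ and $k_j=k_{j-1}\cdot4Ra_j/a_{j-1}$. The factor here is the number $T$ of copies in step $j$. Let $k=k_{r+1}$, so that $k/a_{r+1}=(4R)^{r+1}/z$. By the first property in Lemma~\ref{lem:lift}, every member $\mu$ of $\cF_{r+1}$ has
\[
\OPT_k(\mu)\ge(1-1/R)^{r+1}\ge\tfrac12 .
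\]
Now consider an $r$-round algorithm with $n^c=Q_{r+1}$ queries that returns at most $k$ elements. Since $(4R)^{r+1}\le(32r)^{2r}\le\Gamma^2$, hardness and \eqref{eq:z} give
\[
\E[f_\mu(S)]\le\frac{5(r+1)+(4R)^{r+1}}z\le\frac{2\Gamma^2}z<\tfrac12n^{-1/\Gamma}.
\]
Some member of $\cF_{r+1}$ therefore satisfies the inequality of the theorem.

\paragraph{Size of the Instance.}
All weights in $\cF_{r+1}$ are multiples of $\Delta^{-4(r+1)}$, and the mass is at most $2$. Scaling by $\Delta^{4(r+1)}$ gives unweighted instances with at most $2\Delta^{4(r+1)}\le\Delta^{9r}\le n$ points. We have $k\le a_{r+1}\le N_{r+1}=\sqrt\Delta\le n$. Adding elements that cover nothing brings the ground set to size $n$.\qed

\section{Simple Lower Bound for Reconstruction}\label{sec:rec}
Each lift in Section~\ref{sec:lb} multiplies the number of points. This forces $\rho$ to grow with $r$ and causes the factor $\log\log\log n$. For reconstruction, the hidden part of the instance may carry very little of the weight, and a simpler lift only adds points.

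\begin{theorem}\label{thm:rec}
Let $c,r\ge1$ be integers, let $\rho=4c+2$, and let $n\ge(2\rho^r+1)^{4\rho^r}$. No $r$-round algorithm with $n^c$ queries reconstructs every coverage function with $n$ elements and at most $n$ points with probability at least $2/3$. In particular, reconstruction with polynomially many queries requires $\Omega(\log\log n)$ rounds.
\end{theorem}
\begin{proof}
Put $z=\lfloor n^{1/(4\rho^r)}\rfloor$. For $0\le j\le r$, let $N_j=z^{\rho^j}$ and $d_j=2\rho^{r-j}$. The number $\Delta=N_j^{d_j}$ does not depend on $j$. We have $\Delta^2\le n\le\Delta^4$, $\Delta>6r$ and $z\ge d_0+1$. We define random measures $\mu_j$ on ground sets $X_j$ of size $N_j$, such that all outcomes of $\mu_j$ are $d_j$-equivalent and have at most $(j+1)\Delta$ atoms.

Fix $d_0+1$ elements of $X_0$. According to a fair coin, $\mu_0$ gives unit weight either to all their even subsets or to all their odd subsets. The two outcomes are $d_0$-equivalent, have $2^{d_0}\le\Delta$ atoms, and define different coverage functions. Without queries, reconstruction succeeds with probability at most $1/2$.

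Given $\mu_j$, of mass $w$, draw a uniformly random injection $\iota:X_j\to X_{j+1}$. Move each atom $U$ to $\iota(U)\cup(X_{j+1}\setminus\iota(X_j))$, and call the result $\sigma_{\mu_j,\iota}$. Let $\lambda$ give weight $w$ to every subset of $X_{j+1}$, and fix one outcome $\mu^*$ of $\mu_j$. The measure $\lambda-\sigma_{\mu^*,\iota}$ is non-negative, so it is $d_{j+1}$-equivalent to a measure $\xi_\iota$ with at most $\Delta$ atoms. Put $\mu_{j+1}=\sigma_{\mu_j,\iota}+\xi_\iota$. Every outcome is $d_{j+1}$-equivalent to $\lambda$, and
\[
f_{\mu_{j+1}}(S)=f_{\xi_\iota}(S)+
\begin{cases}
f_{\mu_j}(\iota^{-1}(S))&\text{if }S\subseteq\iota(X_j),\\
w&\text{otherwise.}
\end{cases}
\]

Given $\iota$, this value can depend on the outcome of $\mu_j$ only if $S\subseteq\iota(X_j)$ and $|S|>d_j$. For a fixed $S$, that event has probability at most $(N_j/N_{j+1})^{d_j}=\Delta^{-4c-1}$. An algorithm for $\mu_j$ can thus draw $\iota$ and simulate an algorithm for $\mu_{j+1}$. Except with probability $n^c\Delta^{-4c-1}\le1/\Delta$, it answers the first round without queries. Each later query costs at most one query, and a correct reconstruction of $f_{\mu_{j+1}}$ yields $f_{\mu_j}$.

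After $r$ such steps, we find that $r$ rounds reconstruct $f_{\mu_r}$ with probability at most $1/2+r/\Delta<2/3$. The instance has at most $(r+1)\Delta\le n$ points and $N_r\le n$ elements, and we pad the ground set as before.
\end{proof}

\section{Conclusions}\label{sec:conc}
Maximum coverage on polynomially many points can be approximated within $1-1/e$ in $O(\log\log n)$ rounds, and no constant approximation is possible in $o(\log\log n/\log\log\log n)$ rounds. Coverage is therefore exponentially easier than general SMCC in the adaptive complexity model, although the two have the same polynomial-time approximation threshold.

Three questions remain open. First, we have not closed the factor of $\log\log\log n$ for approximate maximization with polynomially many queries. Second, \PB{} needs exact values and a large polynomial number of queries, and we do not know whether its adaptivity can be achieved with a noisy oracle or with nearly linear query complexity. Third, our algorithm is not efficient for coverage functions with exponentially many points, such as the exact expected spread of an independent cascade. For these functions the adaptivity of a constant approximation lies between the bound of Theorem~\ref{thm:lb} and $O(\log n)$.

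\end{document}
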